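\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{coro}{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\p}{\partial}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\negl}{O(L^{-\infty})}
\newcommand{\Proof}{\noindent\textbf{Proof. }}
\newcommand{\QED}{\hfill$\blacksquare$\medskip}

\begin{document}

\title{Semi-classical limit of the dynamo growth rate and concentration on the separatrices of an integrable flow}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the leading eigenvalue of the magnetic induction operator on a three dimensional torus, when the diffusivity $\epsilon$ goes to zero. The velocity is the steady field $(\p_2\psi,-\p_1\psi,f(\psi))$, where $\psi(x_1,x_2)$ is a Morse function. For the Roberts flow, Soward predicted in 1987, by matched asymptotic expansions, the growth rate $\ln\ln(1/\epsilon)/\ln(1/\epsilon)$. We prove this law, with its first three terms.

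The same law holds, with explicit constants, for a generic pair $(\psi,f)$ and for every ABC flow with exactly one vanishing coefficient. The leading constant is the largest exponent of a saddle of $\psi$, and the fastest fields concentrate on separatrices where this exponent is attained. The proof is a blow-up analysis at the scale $\sqrt\epsilon$, which reduces the spectral problem to a finite matrix.
\end{abstract}

\tableofcontents

\section{Introduction}

A magnetic field carried by a conducting fluid is stretched by the motion and damped by diffusion. When stretching wins, the field grows exponentially and the flow is called a dynamo. If the fluid particles move on a family of invariant surfaces, the growth cannot be sustained without diffusion, and its rate tends to zero with the diffusivity. We want to know how fast.

For the flows considered here, exponential stretching occurs only at hyperbolic orbits and on the separatrices which join them. One expects the field to gather there. We shall show that it does, and that the growth rate can be computed from the exponents of these orbits and the circulation along the separatrices.

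\subsection{Formulation of the dynamo problem}

Let $\T^2$ be a flat torus and $V=\T^2\times\R/2\pi\mathbb Z$. Given real functions $\psi\in C^\infty(\T^2)$ and $f\in C^\infty(\R)$, we consider the divergence free field
\begin{equation}\label{flow}
U=(u,f(\psi)),\qquad u=(\p_2\psi,-\p_1\psi).
\end{equation}
It is a steady solution of the Euler equations when $\Delta\psi$ is a function of $\psi$. The \emph{Roberts flow} is the case $\psi=\sin x_1\sin x_2$, $f(\psi)=K\psi$, with $K\ne0$ and periods $2\pi$.

The induction operator acts on divergence free fields by
\[
\mathcal L_\epsilon B=\epsilon\Delta B-U\cdot\nabla B+B\cdot\nabla U,\qquad \Delta=\textstyle\sum\p_i^2 .
\]
Its spectrum is discrete, and it preserves the fields which depend on $x_3$ through a factor $e^{ikx_3}$. We denote by $\gamma_k(\epsilon)$ the largest real part of an eigenvalue of wave number $k$. Since $\gamma_{-k}=\gamma_k$, we take $k\geq0$. The \emph{growth rate} is $\gamma(\epsilon)=\max_k\gamma_k(\epsilon)$. Throughout the paper,
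\[
\Lambda=\ln(1/\epsilon),\qquad \beta=k\sqrt\epsilon .
\]

\subsection{Limit of the growth rate and Soward's law}

A dynamo is \emph{fast} when $\gamma(\epsilon)$ stays above a positive constant (see \cite{AK,CG}). For a smooth flow this requires exponential stretching \cite{Vi} and even positive topological entropy \cite{KY}. A smooth steady fast dynamo on the three-torus has recently been constructed by Coti Zelati, Sorella and Villringer \cite{CSV}. The flows (\ref{flow}) have zero entropy, so they are not fast, but the general theorems give no rate.

For smooth helical flows, modes localized on a regular stream surface grow at the rate $\epsilon^{1/3}$. This was found formally by Gilbert \cite{Gi}. Rigorous results are due to G\'erard-Varet and Rousset \cite{GR} and, for the eigenvalues themselves, to Navarro-Fern\'andez and Villringer \cite{NV}.

Separatrices are expected to be much more efficient. Roberts \cite{Ro} computed growth rates for his flow, and Childress \cite{Ch} introduced a boundary layer theory for it. Soward \cite{So} extended this theory to short vertical wavelengths and arrived at the law
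\begin{equation}\label{soward}
\gamma(\epsilon)\sim\frac{\ln\Lambda}{\Lambda},\qquad\text{attained for }\beta\sim\Lambda^{-1/2}.
\end{equation}
This is the classical example of an ``almost fast'' dynamo. The derivation is formal, and we know of no proof of either the upper or the lower bound in (\ref{soward}). The boundary layer theory has been justified for a steady passive scalar by Novikov, Papanicolaou and Ryzhik \cite{NPR}, but in that problem there is no stretching.

\subsection{Concentration of the leading eigenfunction}

Our approach has points in common with the work of Holcman and Kupka \cite{HK} on the first eigenfunction of a scalar operator with a Morse--Smale drift. They localize the eigenfunction near the recurrent set and blow it up transversally at the scale $\sqrt\epsilon$. Along an orbit the limit equation is parabolic, and they solve it by a gauge transformation and a Gaussian formula. The components which carry the eigenfunction are selected by a local growth rate, the topological pressure.

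For a magnetic field this local rate is zero at every saddle. Indeed, at a saddle of exponent $\lambda$ a scalar is lost at the rate $\lambda$, while the unstable component of $B$ is stretched at the same rate. A sheet of magnetic flux can therefore stay at a saddle, and the growth comes from the exchange of flux between these sheets. We apply a similar blow-up to the separatrices in order to compute this exchange. In words, our result is:

\medskip
\noindent\textbf{\emph{For the Roberts flow and for a generic flow (\ref{flow}), the growth rate is equivalent to $\lambda\ln\Lambda/\Lambda$, where $\lambda$ is the largest exponent of a saddle. The fastest fields concentrate on separatrices where this exponent is attained.}}

\subsection{Notations and Assumptions}

The first assumption is always in force.

\medskip
I) The function $\psi$ is a Morse function.
\medskip

A \emph{graph} $\Gamma$ is a connected component of a level set $\{\psi=c_\Gamma\}$ which contains a saddle. On a torus there is at least one. Its \emph{edges} are the nonconstant orbits of $u$ in $\Gamma$. The \emph{exponent} of a saddle $P$ is $\lambda_P=|\det\operatorname{Hess}\psi(P)|^{1/2}$.

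Let $j$ be an edge leaving $P$. Two edges arrive at $P$. The streamlines which follow $j$ on the side $\psi>c_\Gamma$ come from one of them, denoted by $j^+$. Those on the side $\psi<c_\Gamma$ come from the other, denoted by $j^-$. We define a matrix indexed by the edges of $\Gamma$:
\begin{equation}\label{A}
(A_\Gamma\nu)_j=\sqrt{\frac{\ell_j}{4\pi}}\,(\nu_{j^+}-\nu_{j^-}),\qquad \ell_j=\int_j|u|\,ds .
\end{equation}
Its spectral radius is denoted by $r_\Gamma$. For the sharp law we assume, for every graph:

\medskip
II) $f'(c_\Gamma)\neq0$.

III) The saddles of $\Gamma$ have a common exponent $\lambda_\Gamma$, and $r_\Gamma>0$.
\medskip

\noindent We then set
\[
\sigma_\Gamma=|f'(c_\Gamma)|\,r_\Gamma,\qquad \lambda=\max_\Gamma\lambda_\Gamma,\qquad
\sigma=\max\{\sigma_\Gamma:\lambda_\Gamma=\lambda\}.
\]
A graph is \emph{dominant} when $(\lambda_\Gamma,\sigma_\Gamma)=(\lambda,\sigma)$.

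\subsection{Expression of the constants in some cases}\label{examples}

(i) \emph{A graph with one saddle.} It has two edges, and $1^\pm=2^\mp$. With $s_j=\sqrt{\ell_j/4\pi}$,
\[
A_\Gamma=\pm\begin{pmatrix}s_1&-s_1\\-s_2&s_2\end{pmatrix},\qquad r_\Gamma=s_1+s_2 .
\]
Thus III holds whenever the critical values of $\psi$ are distinct, and I--III hold on an open and dense set of pairs $(\psi,f)$.

(ii) \emph{The Roberts flow.} There is one graph, with four saddles of exponent $1$ and eight edges with $\ell_j=2$. Number the sides of $(0,\pi)^2$ cyclically along the flow, and let $j'$ be the image of $j$ by $x\mapsto-x$. Then $j^+=j-1$ and $j^-=(j-1)'$, and symmetrically for $j'$. The matrix $A_\Gamma$ vanishes on even vectors. On odd vectors it is $\sqrt{2/\pi}$ times a cyclic shift. Hence $\lambda=1$ and $\sigma^2=2K^2/\pi$.

(iii) \emph{ABC flows with exactly one vanishing coefficient.} Up to symmetries, $\psi=\mathsf B\cos x_1+\mathsf C\sin x_2$ and $f(\psi)=\psi$, with $\mathsf B,\mathsf C>0$. Both saddles have the exponent $\sqrt{\mathsf{BC}}$. If $\mathsf B\ne\mathsf C$, they lie on different levels and (i) applies. If $\mathsf B=\mathsf C$, there is one graph with four edges, $\ell_j=4\mathsf B$ and $j^\pm=j\mp1$ modulo $4$. Then $r_\Gamma=2\sqrt{\mathsf B/\pi}$.

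\section{Main Results}

We denote by $W$ the inverse of $x\mapsto xe^x$ on $[0,\infty)$.

\begin{theorem}\label{main}
Let $U$ be given by (\ref{flow}), with $\psi$ a Morse function.
\begin{enumerate}
\item There is a constant $C$ such that $\gamma(\epsilon)\le C\ln\Lambda/\Lambda$ for all small $\epsilon$.
\end{enumerate}
Assume in addition II and III. Then, as $\epsilon\to0$:
\begin{enumerate}
\setcounter{enumi}{1}
\item If $k=k(\epsilon)$ is such that $\beta\Lambda\to\infty$ and $\beta\ln\Lambda\to0$, then
\begin{equation}\label{disp}
\gamma_k(\epsilon)=\frac{2\lambda}{\Lambda}\,W\Big(\frac{\sigma\beta\Lambda}{2\lambda}\Big)-\beta^2+o\Big(\frac1\Lambda\Big).
\end{equation}
\item The growth rate satisfies
\begin{equation}\label{law}
\gamma(\epsilon)=\frac{\lambda}{\Lambda}\Big(\ln\Lambda-2\ln\ln\Lambda+\ln\frac{\sigma^2}{\lambda}-1+o(1)\Big),
\end{equation}
and the wave numbers at which it is attained satisfy $\epsilon k^2\Lambda\to\lambda$.
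\item Let $B_\epsilon$ be an eigenfunction with one of these wave numbers, normalized in $L^2(V)$, whose eigenvalue has real part $\gamma(\epsilon)$. Every weak limit of the measures $|B_\epsilon|^2dx$ is carried by the sets $\Gamma\times\R/2\pi\mathbb Z$ with $\Gamma$ dominant.
\end{enumerate}
\end{theorem}

Together with paragraph \ref{examples}, this gives:

\begin{coro}
Soward's law (\ref{soward}) holds. More precisely, for the Roberts flow,
\[
\gamma(\epsilon)=\frac1\Lambda\Big(\ln\Lambda-2\ln\ln\Lambda+\ln\frac{2K^2}{\pi}-1+o(1)\Big).
\]
For an ABC flow with coefficients $0,\mathsf B,\mathsf C$ and $\mathsf{BC}\neq0$, we have $\gamma(\epsilon)\sim\sqrt{|\mathsf{BC}|}\,\ln\Lambda/\Lambda$.
\end{coro}

\noindent\textbf{Remarks.} The theorem concerns true eigenvalues, for every small $\epsilon$. No symmetry is imposed on the magnetic field.

For the Roberts flow, the prediction and the boundary layer picture belong to Childress and Soward. Our contribution is the proof, and the extension to general $\psi$ and $f$ through the matrices (\ref{A}).

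\subsection{Description of the method}

The main difficulty is at the saddles, where the field can be amplified by a power of $1/\epsilon$. We avoid it by expressing $B$ through two scalars, the vertical components of the electric and of the magnetic field. They are transported without stretching, and energy estimates for them lose only powers of $\Lambda$. This is a variant of the classical use of a flux function in planar problems \cite{CG}. In section \ref{conc}, these estimates show that the field concentrates on the graphs.

In section \ref{blow} we perform the blow-up. Along an edge it leads to a triangular system of heat equations. Near a saddle the two scalars obey a transport equation in a weak sense. Composing the two, we find that one number per edge determines the solution.

In section \ref{proof} we solve the resulting finite system. The operator has no positivity, so the Krein--Rutman theorem used in \cite{HK} is not available. We obtain eigenvalues from the maximum modulus principle, as is usual in the theory of resonances.

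\section{Concentration on the separatrices}\label{conc}

We use the parameters
\[
h=\sqrt\epsilon,\qquad L=\ln(1/h)=\Lambda/2,\qquad T=\sqrt L,\qquad R=h^{-1/4}.
\]
The notation $X\preceq Y$ means that $X\le L^CY$ for small $h$ and some constant $C$. A quantity is \emph{negligible}, or $\negl$, if it is $O(L^{-N})$ for every $N$. Thus $e^{-cT}$ is negligible, while $e^{CT}=h^{-o(1)}$. Constants may depend on the number of derivatives involved. We fix $\chi\in C_c^\infty((-2,2);[0,1])$, equal to $1$ on $[-1,1]$. For functions on $\T^2$ we set
\[
\|w\|^2=h^{-1}\int_{\T^2}|w|^2dx,\qquad \|w\|_N=\sum_{l\le N}\|(h\nabla)^lw\|.
\]

\subsection{Coordinates near a graph}

Near $\Gamma$, the blown-up variable is $\xi=(\psi-c_\Gamma)/h$. The \emph{layer} $\mathcal N_\Gamma$ is the component of $\{|\xi|\le R\}$ which contains $\Gamma$.

Across each edge $j$ we fix a short transversal, and we let $t=t_j$ be the time of the flow of $u$, counted from this transversal. On the box
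\[
Q_j=\{|t|\le T,\ |\xi|\le2R\}
\]
we have $u\cdot\nabla=\p_t$ and $h^{-1}dx=dt\,d\xi$. The change of variables between $x$ and $(t,\psi)$ has derivatives $O(e^{CT})$ in both directions. We denote by $q(t)$ the speed $|u|$ on the edge. It decays exponentially as $|t|\to\infty$, it satisfies $|q'|\le Cq$, and $\int_\R q^2dt=\ell_j$.

Suppose that $j$ leaves the saddle $P$. The isochore Morse lemma \cite{CV} gives smooth coordinates near $P$ in which $\psi-c_\Gamma=XY$ and the area form is $g(XY)\,dX\wedge dY$, with $g$ smooth. We order them so that $g>0$. Then
\[
u=g^{-1}(X\p_X-Y\p_Y),\qquad g(0)=1/\lambda_P .
\]
Continue $t_j$ backward and $t_{j^\pm}$ forward along the streamlines. Up to smooth functions of $\psi$, they are equal to $g\ln|X|$ and $-g\ln|Y|$. For $0<\pm\xi\le4R$, the travel time from the transversal of $j^\pm$ to that of $j$ is therefore $\tau(\xi)+O(h^{1/2})$, where
\begin{equation}\label{tau}
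\tau(\xi)=\lambda_P^{-1}(L-\ln|\xi|)+\tau_j^\pm\ \ge\ \frac{L}{2\lambda_P}
\end{equation}
and the $\tau_j^\pm$ are constants.

The \emph{corner} $C_j^\pm$ is the region swept by the streamlines with $0<\pm\xi\le2R$, between the section $t_{j^\pm}=T$ and the section $t_j=-T$. In a corner $|X|+|Y|\le Ce^{-cT}$, and so
\begin{equation}\label{corner}
|\nabla\psi|\le Ce^{-cT},\qquad |h\nabla t_j|\le \frac{Ch}{|X|}\le \frac{Ce^{-cT}}{|\xi|}.
\end{equation}
The boxes and the corners cover $\mathcal N_\Gamma$, up to a null set.

\subsection{The two scalar equations}

Let $e^{ikx_3}(B_1,B_2,B_3)$ be an eigenfunction with eigenvalue $p$. We set
\[
a=(-B_2,B_1),\qquad z=p+\beta^2,\qquad \zeta=z+ikf(\psi),\qquad \D=\zeta+u\cdot\nabla-h^2\Delta .
\]
The horizontal part of the eigenvalue equation is the case $\alpha=0$ of
\begin{equation}\label{eq}
\D a+\sum_{l=1}^2a_l\nabla u_l=\alpha F\nabla\psi\qquad\text{on }\T^2 .
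\end{equation}
Conversely, let $k\ne0$ and let $a\ne0$ solve (\ref{eq}) with $\alpha=0$. Define $B_3$ by $\dv B=0$. Then $(\mathcal L_\epsilon-p)B$ is vertical and divergence free, hence zero, and $p$ is an eigenvalue.

When $\alpha=0$ and $a\neq0$, the energy identity gives $\re z\le\beta_0^2:=\sup|\nabla u|$. In particular $\re p\ge0$ implies $\beta\le\beta_0$.

The right hand side of (\ref{eq}) will serve only to prove that eigenvalues exist. Here $\alpha\in\mathbb C$, and $F=F(t,\xi)\geq0$ is a fixed nonzero smooth function with compact support in $\{\xi>0\}$. It is placed in the box of one edge $j_0$ of a graph $\Gamma_0$, and is zero elsewhere. We write
\[
z_\Gamma=z+ikf(c_\Gamma).
\]
In sections \ref{conc} and \ref{blow} we consider any sequence of solutions of (\ref{eq}) such that
\begin{equation}\label{standing}
h\to0,\qquad \beta\le\beta_0,\qquad \re z\ge1/L,\qquad \|a\|+|\alpha|=1,
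\end{equation}
and such that either $\alpha=0$ or $z_{\Gamma_0}\to0$.

We introduce the functions
\[
n=h^{-1}u\cdot a,\qquad E=h\dv a-n,\qquad \omega=\p_1a_2-\p_2a_1 .
\]
For an eigenfunction, $-hE$ is the vertical electric field and $\omega=-ikB_3$.

\begin{lem}
Let $\nabla^\perp=(-\p_2,\p_1)$. For any vector field $v$, with $[u,v]=u\cdot\nabla v-v\cdot\nabla u$,
\begin{equation}\label{va}
\D(v\cdot a)=\alpha F\,v\cdot\nabla\psi+[u,v]\cdot a+h^2\Delta v\cdot a-2h^2\sum_l\p_l(\p_lv\cdot a).
\end{equation}
Moreover,
\begin{align}
\zeta a&=h\nabla E-\omega\nabla\psi+h^2\nabla^\perp\omega+\alpha F\nabla\psi,\label{za}\\
\D\omega&=i\beta f'(\psi)\,n+\alpha\,u\cdot\nabla F,\label{om}\\
\D E&=-i\beta f'(\psi)\nabla\psi\cdot a-h\omega\Delta\psi+\alpha h\dv(F\nabla\psi).\label{E}
\end{align}
\end{lem}

\Proof Formula (\ref{va}) is the Leibniz rule. Formula (\ref{za}) follows from (\ref{eq}) and the identities
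\[
u\cdot\nabla a+\sum_l a_l\nabla u_l=\nabla(u\cdot a)+\omega\nabla\psi,\qquad
\Delta a=\nabla\dv a+\nabla^\perp\omega .
\]
The curl of (\ref{za}) is (\ref{om}), because $\curl(\zeta a)=\zeta\omega-i\beta f'n$ and $\curl(w\nabla\psi)=u\cdot\nabla w$. Finally, apply $h\dv-h^{-1}u\,\cdot$ to (\ref{za}). The left hand side becomes $\zeta E+i\beta f'\nabla\psi\cdot a$. On the right, the two terms containing $\nabla\omega$ cancel, since $u\cdot\nabla^\perp\omega=-\nabla\psi\cdot\nabla\omega$. This gives (\ref{E}). \QED

These identities do not require (\ref{standing}). If $k=0$, $\alpha=0$ and $\re p>0$, the operator $\D$ is injective. We then get successively $\omega=0$, $E=0$, $a=0$ and $B_3=0$. Hence $\gamma_0(\epsilon)\le0$, as is well known.

\subsection{A priori estimates}

\begin{lem}\label{apriori}
For $w\in\{a,n,E,\omega\}$ and all integers $l,N\geq0$,
\[
\|\zeta^lw\|_N+\|\zeta^l\,u\cdot\nabla w\|_N\preceq1 .
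\]
The traces of $\zeta^lw$ and $h\nabla w$ on the sections $t=\pm T$ of a box are $\preceq1$ in $L^2(d\xi)$.
\end{lem}

\Proof For any function $w$ we have $\re\langle\D w,w\rangle=\re z\,\|w\|^2+\|h\nabla w\|^2$. Therefore
\begin{equation}\label{energy}
\D w=S_0+h\dv S_1\quad\Longrightarrow\quad\|w\|_1\le CL(\|S_0\|+\|S_1\|).
\end{equation}
The functions $(h\nabla)^l\zeta$, $l\ge1$, are bounded. Hence the commutator of $\D$ with $(h\nabla)^N$ is bounded from $\|\cdot\|_N$ to $\|\cdot\|$, and the same identity yields
\begin{equation}\label{reg}
\|w\|_{N+1}\le C(\|w\|_N+\|\D w\|_N).
\end{equation}

By (\ref{eq}) and (\ref{reg}), all the norms $\|a\|_N$ are bounded. Formula (\ref{va}) with $v=u$ gives $\|\D n\|_N\le C\|a\|_{N+1}$. So (\ref{energy}) and (\ref{reg}) give $\|n\|_N\preceq1$. The same bound follows for $\omega$ by (\ref{om}), and for $E$ by its definition.

Suppose that the bounds on $\zeta^{l'}w$ hold for $l'<l$ and all $N$. If $\alpha\neq0$, $\zeta$ is bounded on the support of $F$. So (\ref{za}) gives the bound on $\zeta^la$. The commutators of $\zeta^l$ with $h\nabla$ and with $\D$ involve only lower powers of $\zeta$, since $u\cdot\nabla\zeta=0$. The preceding argument then applies to $\zeta^ln$, $\zeta^l\omega$ and $\zeta^lE$.

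The bound on $u\cdot\nabla w$ follows from $u\cdot\nabla w=\D w-\zeta w+h^2\Delta w$. It implies the bound on the traces, because $u\cdot\nabla=\p_t$. \QED

The next lemma shows that the field cannot live only near the critical points.

\begin{lem}\label{notcrit}
Let $\chi_0$ be a fixed smooth function with $u\cdot\nabla\chi_0=0$. Uniformly for $0<\eta\le1$,
\[
\|\chi_0a\|\preceq\eta^{-1}\big(\|\chi_0\nabla\psi\cdot a\|+|\alpha|+h\big)+\eta .
\]
\end{lem}

\Proof We apply (\ref{energy}) to $\chi_0E$. By (\ref{E}) and Lemma \ref{apriori},
\[
\|\chi_0h\nabla E\|\preceq\|\chi_0\nabla\psi\cdot a\|+|\alpha|+h .
\]
Where $|\nabla\psi|\le\eta$, formula (\ref{za}) and $|\zeta|\ge1/L$ give
\[
|a|\le L\big(|h\nabla E|+\eta|\omega|+h^2|\nabla\omega|+|\alpha|F\big).
\]
Elsewhere, $|a|\le\eta^{-1}(|\nabla\psi\cdot a|+h|n|)$. \QED

\subsection{Decay estimate away from the separatrices}

\begin{lem}\label{decay}
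The restriction of $a$ to the complement of the layers has norm $\preceq h^{1/4}$.
\end{lem}

\Proof Let $\delta=hR=h^{3/4}$. Define $\chi_1=1-\chi(2(\psi-c)/\delta)$ near each graph and each extremum of $\psi$, where $c$ is the corresponding critical value, and $\chi_1=1$ elsewhere. On the support of $\chi_1$ we have $|\nabla\psi|^2\ge\delta/C$, since $\psi$ is Morse. The field $v=\chi_1\nabla\psi/|\nabla\psi|^2$ satisfies
\[
|\nabla v|\le C/\delta,\qquad|\nabla^2v|\le C/\delta^2,\qquad |[u,v]|\le C\chi_1/|\nabla\psi| .
\]
Also $[u,v]\cdot\nabla\psi=u\cdot\nabla\chi_1=0$. Thus $[u,v]=\mu u$ with $|\mu|\le C/\delta$, and $[u,v]\cdot a=\mu hn$. The field $v$ vanishes on the support of $F$. From (\ref{va}) and (\ref{energy}) we get $\|v\cdot a\|\preceq h/\delta$. Since
\[
\chi_1|a|\le|\nabla\psi|\,|v\cdot a|+Ch\delta^{-1/2}|n|,
\]
it follows that $\|\chi_1a\|\preceq h^{1/4}$.

It remains to treat an extremum $P$. There the eigenvalues of $\nabla u$ are imaginary and nonzero. After a constant real linear change of the components of $a$, the matrix of the term $\sum a_l\nabla u_l$ is antisymmetric at $P$. Its symmetric part is then $O(\delta^{1/2})$ on the support of the local cutoff $\chi_2=\chi((\psi-\psi(P))/\delta)$. The scalar product of (\ref{eq}) with $\chi_2^2a$ gives
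\[
(L^{-1}-C\delta^{1/2})\|\chi_2a\|^2\le\big\|\,|h\nabla\chi_2|\,a\big\|^2\le Ch^2/\delta ,
\]
which completes the proof. \QED

\section{Blow-up analysis near a graph}\label{blow}

We fix a graph $\Gamma$ and write
\[
b=\beta f'(c_\Gamma),\qquad \zeta_0(\xi)=z_\Gamma+ib\xi .
\]
The spaces $H^N$ are the Sobolev spaces on the line $\R_\xi$. Since $|\zeta_0|\ge1/L$, multiplication by $1/\zeta_0$ has norm $\preceq1$ on each of them.

\subsection{The case of edges}

On a box $Q_j$ we have $a=m\nabla\psi+hn\nabla t$, where $m=v\cdot a$ and $v=\p/\p\psi$ is the coordinate field. The blown-up operator is
\[
\D_0=\p_t+\zeta_0-q(t)^2\p_\xi^2 .
\]
Let $(m_j,E_j,\omega_j)$ be the solution on $[-T,T]\times\R$, in the Schwartz class in $\xi$, of
\begin{equation}\label{model}
\begin{aligned}
\D_0m_j&=\alpha F,\\
\D_0E_j&=-ibq^2m_j+\alpha q^2\p_\xi F,\\
\D_0\omega_j&=ib(q^2\p_\xi m_j-E_j)+\alpha\p_tF,
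\end{aligned}
\end{equation}
with the following data at $t=-T$:
\[
E_j=\chi(\xi/R)E,\qquad\omega_j=\chi(\xi/R)\omega,\qquad m_j=(\p_\xi E_j-\omega_j)/\zeta_0 .
\]
We have $\D_0\zeta_0=\zeta_0\D_0-2ibq^2\p_\xi$ and $\D_0\p_\xi=\p_\xi\D_0-ib$. It follows that $\D_0$ annihilates $\zeta_0m_j-\p_\xi E_j+\omega_j-\alpha F$. This function vanishes at $t=-T$, so for all $t$
\begin{equation}\label{constraint}
\zeta_0m_j=\p_\xi E_j-\omega_j+\alpha F .
\end{equation}

\begin{prop}\label{edge}
For $w\in\{m,E,\omega\}$,
\begin{equation}\label{approx}
\sup_{|t|\le T}\|\chi(\xi/R)w(t)-w_j(t)\|_{L^2(d\xi)}\preceq h^{1/5}.
\end{equation}
Moreover,
\begin{equation}\label{localobs}
\|1_{\mathcal N_\Gamma}\nabla\psi\cdot a\|\preceq\max_{j\subset\Gamma}\|m_j(-T)\|_{H^{-2}}+|\alpha|+\negl .
\end{equation}
\end{prop}

\Proof Call a function on $Q_j$ \emph{small} if it is $O(h^{1/5})$ in $L^2(dt\,d\xi)$, as well as each of its $\xi$-derivatives. Let $w\in\{m,n,E,\omega\}$. By Lemma \ref{apriori}, the functions $w$ and $\p_tw$ are $O(e^{CT})$ in $L^2$, and so are their images by any fixed powers of $\p_\xi$ and $h\p_t$. Now
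\[
h^2\Delta=|\nabla\psi|^2\p_\xi^2+h\big(2\nabla\psi\cdot\nabla t\,\p_\xi\p_t+|\nabla t|^2h\p_t^2+\Delta\psi\,\p_\xi+h\Delta t\,\p_t\big).
\]
On $Q_j$ we have $|\nabla\psi|^2-q^2=O(h^{3/4}e^{CT})$ and $\zeta-\zeta_0=O(h^{1/2})$, with the same bounds for the $\xi$-derivatives. Hence the functions
\[
(\D-\D_0)w,\qquad \nabla\psi\cdot a-q^2m,\qquad h\dv a-q^2\p_\xi m
\]
are small.

We use (\ref{va}), with $[u,v]=0$, together with (\ref{om}) and (\ref{E}). They show that $(m,E,\omega)$ solves (\ref{model}) up to small errors. The scalar product of (\ref{za}) with $v$ shows that it satisfies (\ref{constraint}) up to the error $(\zeta_0-\zeta)m+h^2v\cdot\nabla^\perp\omega$. This error and its $t$-derivative are small, so its trace at $t=-T$ is $O(h^{1/5})$ with all $\xi$-derivatives. Multiplication by $\chi(\xi/R)$ adds errors $O(e^{CT}/R)$, which are small too.

The equation $\D_0w=0$ is solved by a Gaussian formula for the Fourier transform in $\xi$:
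\begin{equation}\label{gauss}
\hat w(t,\eta)=\exp\Big(-z_\Gamma(t-t_0)-\int_{t_0}^tq(s)^2\big(\eta+b(t-s)\big)^2ds\Big)\,\hat w\big(t_0,\eta+b(t-t_0)\big).
\end{equation}
For $-T\le t_0\le t\le T$, this propagator has norm $\preceq1$ on each $H^N$. Duhamel's formula, applied successively to $m$, $E$ and $\omega$, proves (\ref{approx}).

In the corners, and where $t\le-T+1$ in a box, $|\nabla\psi|$ is negligible. In the rest of the layer we may replace $\nabla\psi\cdot a$ by $q^2m_j$. For $t_0=-T$ and $t\ge-T+1$, we keep only $s\in[t-1,t]$ in (\ref{gauss}). The exponential is then at most $Ce^{-cq(t)^2\eta^2}$ in modulus. Thus
\[
q(t)^2\|m_j(t)\|_{L^2}\preceq\|m_j(-T)\|_{H^{-2}}+|\alpha|,
\]
and (\ref{localobs}) follows. \QED

Let us apply Lemma \ref{notcrit} with $\chi_0=1$ and with $\eta$ a sufficiently large negative power of $L$. By the normalization (\ref{standing}), $1\preceq\|\nabla\psi\cdot a\|+|\alpha|$. Lemma \ref{decay} and (\ref{localobs}) then give
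\begin{equation}\label{obs}
1\preceq\max_j\|m_j(-T)\|_{H^{-2}}+|\alpha|,
\end{equation}
where the maximum is taken over the edges of all the graphs.

\subsection{The case of saddles}

Fix an edge $j$. Given functions of $\xi$ indexed by the edges, we denote by $w_*$ the function equal to $w_{j^+}$ for $\xi>0$ and to $w_{j^-}$ for $\xi<0$. With $\tau$ as in (\ref{tau}), let
\[
\vartheta(\xi)=\chi(\xi/2R)\,e^{-\zeta_0(\tau-2T)} .
\]
Since $\re z\geq1/L$, the lower bound in (\ref{tau}) implies
\begin{equation}\label{thetabound}
(1+\tau)|\vartheta|\preceq e^{-cL\re z}.
\end{equation}

\begin{prop}\label{saddle}
Up to errors which are negligible in $H^{-1}$,
\begin{equation}\label{pass}
E_j(-T)=\vartheta\,E_*(T),\qquad
\omega_j(-T)=\vartheta\,\big(\omega_*(T)-ib(\tau-2T)E_*(T)\big).
\end{equation}
\end{prop}

\Proof By (\ref{approx}) and (\ref{thetabound}), we may replace the functions on the right by the true traces multiplied by $\chi(\xi/R)$. We test (\ref{pass}) against $\phi$ with $\|\phi\|_{H^1}=1$.

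Let $\xi_0=e^{-L^{1/3}}$. Both $\xi_0$ and $e^{-cT}/\xi_0$ are negligible. The traces are $\preceq1$ in $L^2$, so the contribution of $\chi(\xi/\xi_0)\phi$ is $\preceq\xi_0^{1/2}$. It remains to consider, for each sign,
\[
\phi_1=1_{\{\pm\xi>0\}}\big(1-\chi(\xi/\xi_0)\big)\chi(\xi/R)\,\phi,\qquad \|\phi_1\|_{L^2}\le1,\quad\|\phi_1'\|_{L^2}\le C/\xi_0 .
\]

In the corner $C_j^\pm$, let $s=-T-t_j$ be the time left before the exit, and let $\varphi=\phi_1(\xi)e^{-\zeta s}$. On the support of $\varphi$ we have $0\le s\le CL$, so $\|\varphi\|\preceq1$. Moreover $u\cdot\nabla s=-1$, $u\cdot\nabla\varphi=\zeta\varphi$ and $F=0$. With $f'=f'(\psi)$, equations (\ref{om}) and (\ref{E}) become
\begin{align*}
u\cdot\nabla(\varphi E)&=\varphi\,G,\qquad\text{where } G=h^2\Delta E-i\beta f'\nabla\psi\cdot a-h\omega\Delta\psi,\\
u\cdot\nabla\big(\varphi(\omega-i\beta f'sE)\big)&=\varphi\,\big(h^2\Delta\omega+i\beta f'h\dv a-i\beta f'sG\big).
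\end{align*}
We integrate over the corner with respect to $h^{-1}dx=dt\,d\xi$.

The left hand sides give the two differences in (\ref{pass}), but with $\zeta$, $\beta f'(\psi)$ and the true travel time in place of $\zeta_0$, $b$ and $\tau$. The coefficients differ by $\preceq h^{1/2}(1+|\zeta|)$. The resulting error is negligible by Lemma \ref{apriori}.

On the right, the terms containing $\nabla\psi\cdot a$ or $h\omega$ are negligible, by (\ref{corner}) and Lemma \ref{apriori}. The other terms are bounded multiples of $\tilde\varphi\,h\dv S$, where
\[
\tilde\varphi\in\{\varphi,\ f'\varphi,\ f's\varphi\},\qquad S\in\{h\nabla E,\ h\nabla\omega,\ a\}.
\]
We integrate them by parts. The boundary terms are $\pm h\int\tilde\varphi\,S\cdot\nabla t\,d\xi$ on the two sections, and they are $O(he^{CT})$. In the interior, (\ref{corner}) gives
\[
|h\nabla\tilde\varphi|\preceq e^{-cT}\big(|\phi_1'|+\xi_0^{-1}(1+|\zeta|)|\phi_1|\big).
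\]
Since $\|(1+|\zeta|)S\|\preceq1$, the interior terms are $\preceq e^{-cT}/\xi_0$. \QED

\begin{coro}\label{rough}
If $\alpha=0$, then $\re z\le C\ln L/L$.
\end{coro}

\Proof By (\ref{thetabound}), (\ref{pass}) and the bounds on the traces, $\|m_j(-T)\|_{H^{-2}}\preceq e^{-cL\re z}+\negl$ for every edge. So (\ref{obs}) gives $1\preceq e^{-cL\re z}$. \QED

\subsection{The limit problem}

From now on we assume II and III. We make the gauge transformation
\[
M_j=e^{\zeta_0t}m_j,\qquad N_j=e^{\zeta_0t}E_j .
\]
The superscripts ``in'' and ``out'' denote the values at $t=-T$ and $t=T$. The unknowns of the limit problem are the numbers
\[
\nu_j=N_j^{\rm out}(0),\qquad \nu_\Gamma=(\nu_j)_{j\subset\Gamma},
\]
and its coefficient is
\[
\kappa_\Gamma(z)=-i\beta f'(c_\Gamma)\,\frac{e^{-z_\Gamma L/\lambda_\Gamma}}{z_\Gamma}.
\]
The exponential accounts for the time spent near a saddle. The pole at $z_\Gamma=0$ reflects the vanishing of the local growth rate.

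\begin{prop}\label{limit}
In addition to (\ref{standing}), assume that
\[
L\re z\to\infty,\qquad\re z\le C\ln L/L,\qquad\beta\ln L\to0,
\]
and that $\kappa_\Gamma(z)$ is bounded for every graph. Then, for every $\Gamma$,
\begin{align}
\nu_\Gamma&=\kappa_\Gamma(z)A_\Gamma\nu_\Gamma+\alpha\nu^F_\Gamma+o(|\nu_\Gamma|+|\alpha|)+\negl,\label{finite}\\
\max_{j\subset\Gamma}\|m_j(-T)\|_{H^{-2}}&\preceq|\nu_\Gamma|+|\alpha|+\negl .\label{control}
\end{align}
Here $\nu^F$ is a fixed vector, with $\nu^F_{j_0}>0$ and all other entries zero.
\end{prop}

\Proof \emph{Step 1: passage through a saddle.} Since $T\re z\to0$, multiplication by $e^{\pm\zeta_0T}$ has norm $\preceq1$ on $H^{-1}$ and $H^{-2}$. Let
\[
Z_j=e^{\zeta_0t}(\omega_j+ibtE_j),\qquad\theta=\chi(\xi/2R)e^{-\zeta_0\tau}.
\]
At $t=\pm T$, relation (\ref{constraint}) reads $\zeta_0M_j=\p_\xi N_j-Z_j$. Proposition \ref{saddle} reads
\[
N_j^{\rm in}=\theta N_*^{\rm out},\qquad Z_j^{\rm in}=\theta\,(Z_*^{\rm out}-ib\tau N_*^{\rm out}),
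\]
up to negligible errors in $H^{-1}$.

For fixed $h$, the function $\theta$ vanishes at $0$ like $|\xi|^{\re z/\lambda_\Gamma}$. So $\theta N_*^{\rm out}$ is absolutely continuous, and its derivative has no Dirac mass. We have $\p_\xi(\zeta_0\tau)=ib\tau-\zeta_0/(\lambda_\Gamma\xi)$, and the derivative of the cutoff is $O(1/R)$. Hence, up to a negligible error in $H^{-2}$,
\begin{equation}\label{Min}
M_j^{\rm in}=\theta\Big(M_*^{\rm out}+\frac{N_*^{\rm out}}{\lambda_\Gamma\xi}\Big).
\end{equation}

\emph{Step 2: the singular term.} Let $\varrho=e^{-L\re z/(2\lambda_\Gamma)}$. Then $|\theta|\le\varrho$ and $\varrho\to0$. We claim that for $w\in H^1$,
\begin{equation}\label{sing}
\int_{\pm\xi>0}\theta w\,\frac{d\xi}{\lambda_\Gamma|\xi|}=\frac{e^{-z_\Gamma L/\lambda_\Gamma}}{z_\Gamma}\,w(0)+O(\varrho\ln L)\|w\|_{H^1}.
\end{equation}
The region $|\xi|\ge1/L$ contributes only to the remainder. For $|\xi|\le1/L$,
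\[
|e^{-ib\xi\tau}w(\xi)-w(0)|\le C(|\xi|\tau+|\xi|^{1/2})\|w\|_{H^1},
\]
and the integral of $\tau+|\xi|^{-1/2}$ over this region is bounded. We are left with
\[
w(0)\int_{0<\pm\xi<1/L}e^{-z_\Gamma\tau}\frac{d\xi}{\lambda_\Gamma|\xi|}=w(0)\int_{\tau(\pm1/L)}^\infty e^{-z_\Gamma s}ds .
\]
Since $\tau(\pm1/L)=L/\lambda_\Gamma+O(\ln L)$, this proves (\ref{sing}).

Let $\bar\beta=\max(\beta,1/L)$ and
\[
Y=\max_{j\subset\Gamma}\big(\|N_j^{\rm out}\|_{H^1}+\bar\beta\|M_j^{\rm out}\|_{H^1}\big),\qquad
\Phi_j=\frac{e^{-z_\Gamma L/\lambda_\Gamma}}{z_\Gamma}(\nu_{j^+}-\nu_{j^-}).
\]
Because $\kappa_\Gamma$ is bounded and $|z_\Gamma|\ge1/L$, we have $\bar\beta|\Phi_j|\le C|\nu_\Gamma|$. We test (\ref{Min}) against $\phi\in H^2$ and apply (\ref{sing}) to $w=\phi N^{\rm out}_{j^\pm}$. Since $\bar\beta\ln L\to0$, we obtain
\begin{equation}\label{dirac}
\|N_j^{\rm in}\|_{H^{-2}}+\bar\beta\|M_j^{\rm in}-\Phi_j\delta_0\|_{H^{-2}}=o(Y)+\negl ,
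\end{equation}
where $\delta_0$ is the Dirac mass at $0$.

\emph{Step 3: propagation along the edge.} After the gauge transformation, (\ref{model}) gives
\begin{align*}
\p_tM_j&=q^2(\p_\xi-ibt)^2M_j+\alpha e^{\zeta_0t}F,\\
\p_tN_j&=q^2(\p_\xi-ibt)^2N_j-ibq^2M_j+\alpha e^{\zeta_0t}q^2\p_\xi F .
\end{align*}
Let $\mathcal H_j$ be the Fourier multiplier with symbol $\exp(-\int_{-T}^Tq^2(\eta-bt)^2dt)$. Then
\begin{equation}\label{out}
M_j^{\rm out}=\mathcal H_jM_j^{\rm in}+\alpha M_j^F,\qquad
N_j^{\rm out}=\mathcal H_j\Big(N_j^{\rm in}-ibM_j^{\rm in}\int_{-T}^Tq^2dt\Big)+\alpha N_j^F .
\end{equation}
The source terms $M_j^F$ and $N_j^F$ are bounded in $H^1$, and they vanish unless $j=j_0$. Let $G_t$ be the heat kernel at the time $\int_t^\infty q^2$. As $b$ and $z_{\Gamma_0}$ tend to $0$,
\[
N_{j_0}^F(0)\longrightarrow\nu_{j_0}^F:=-\iint q^2F\,\p_\xi G_t\,d\xi\,dt .
\]
This number is positive, because $F\geq0$ is supported in $\{\xi>0\}$.

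The symbol of $\mathcal H_j$ is at most $Ce^{-c\eta^2}$ and converges to $e^{-\ell_j\eta^2}$. So $\mathcal H_j$ is uniformly bounded from $H^{-2}$ to $H^1$, and $(\mathcal H_j\delta_0)(0)\to(4\pi\ell_j)^{-1/2}$. Inserting (\ref{dirac}) into (\ref{out}), we first get
\[
Y\le C(|\nu_\Gamma|+|\alpha|)+\negl .
\]
With (\ref{dirac}), this proves (\ref{control}). Evaluating (\ref{out}) at $\xi=0$, we then get
\[
\nu_j=-ib\sqrt{\frac{\ell_j}{4\pi}}\,\Phi_j+\alpha\nu_j^F+o(|\nu_\Gamma|+|\alpha|)+\negl ,
\]
which is (\ref{finite}). \QED

Let $\nu$ be the vector of all the $\nu_j$, and let $\mathcal A(z)$ be the block diagonal matrix with blocks $\kappa_\Gamma(z)A_\Gamma$. By (\ref{obs}) and (\ref{control}) we have $1\preceq|\nu|+|\alpha|$, so the negligible terms can be absorbed. Under the assumptions of Proposition \ref{limit} we conclude that
\begin{equation}\label{final}
(I-\mathcal A(z))\nu=\alpha\nu^F+o(|\nu|+|\alpha|),\qquad (\nu,\alpha)\neq(0,0).
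\end{equation}
This statement is homogeneous in $(a,\alpha)$, so it does not need the normalization in (\ref{standing}).

\section{Proof of Theorem \ref{main}}\label{proof}

Part 1 follows from Corollary \ref{rough}, which uses only assumption I. Indeed, if $\re p\ge1/L$, then $k\neq0$, $\beta\le\beta_0$ and $\re z\geq\re p\geq1/L$.

For the other parts, let $x_\Gamma\geq0$ be the solution of $xe^{xL/\lambda_\Gamma}=\sigma_\Gamma\beta$, that is
\[
x_\Gamma=\frac{\lambda_\Gamma}{L}W\Big(\frac{\sigma_\Gamma\beta L}{\lambda_\Gamma}\Big),\qquad\text{and let}\quad x_*=\max_\Gamma x_\Gamma .
\]
For $\re z>0$ and $\delta\ge0$, the definition of $\kappa_\Gamma$ gives
\begin{equation}\label{sub}
\re z\ge x_\Gamma+\delta/L\quad\Longrightarrow\quad r_\Gamma|\kappa_\Gamma(z)|\le e^{-\delta/\lambda_\Gamma}.
\end{equation}
For fixed $\delta>0$, the matrix $(I-\kappa_\Gamma A_\Gamma)^{-1}$ is then uniformly bounded.

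Recall that $W(X)=\ln X-\ln\ln X+o(1)$ as $X\to\infty$. If $\beta L\to\infty$, it follows that $Lx_*\to\infty$, that $x_*$ is attained at the dominant graphs for small $h$, and that
\begin{equation}\label{gap}
\liminf L(x_*-x_\Gamma)>0\qquad\text{if $\Gamma$ is not dominant.}
\end{equation}
So part 2 states that the largest value of $\re z$ is $x_*+o(1/L)$.

\subsection{Upper bound}\label{upper}

Assume that $\beta\ln L\to0$, and fix $\delta>0$. There is no sequence of eigenvalues such that
\[
L\re z\to\infty\qquad\text{and}\qquad\re z\ge x_*+\delta/L .
\]
Indeed, for such a sequence Proposition \ref{limit} applies with $\alpha=0$, by Corollary \ref{rough} and (\ref{sub}). Since $(I-\mathcal A(z))^{-1}$ is bounded, (\ref{final}) gives $|\nu|=o(|\nu|)$ and $\nu\ne0$, a contradiction.

When $\beta L\to\infty$, this is the upper bound in (\ref{disp}). When $\beta L$ is bounded, it shows that $\gamma_k(\epsilon)\le C/L$.

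\subsection{Existence of the eigenvalue}

Assume that $\beta L\to\infty$ and $\beta\ln L\to0$. It suffices to prove the lower bound along a subsequence of any given sequence $h\to0$. Let $\Gamma_0$ be a dominant graph, and let $\mu$ be an eigenvalue of $A_{\Gamma_0}$ with $|\mu|=r_{\Gamma_0}$. We rescale the spectral parameter:
\[
z(w)=-ikf(c_{\Gamma_0})+x_*+w/L .
\]
For every graph, $|z_\Gamma|\geq x_*$ at $w=0$, and $Lx_*\to\infty$. Hence, locally uniformly in $w\in\mathbb C$,
\[
\kappa_\Gamma(z(w))=\kappa_\Gamma(z(0))\,e^{-w/\lambda_\Gamma}(1+o(1)).
\]
The numbers $\kappa_\Gamma(z(0))$ are bounded by (\ref{sub}). Along a subsequence, $\mathcal A(z(w))$ therefore converges locally uniformly to an entire matrix function $\mathcal A_\infty(w)$, which tends to $0$ as $\re w\to+\infty$. The zeros of $\det(I-\mathcal A_\infty)$ are thus isolated.

The number $\mu\kappa_{\Gamma_0}(z(0))=-i\mu f'(c_{\Gamma_0})/\sigma$ has modulus $1$. We write it as $e^{w_0/\lambda}$ with $\re w_0=0$. Let $y$ be a left eigenvector of $A_{\Gamma_0}$ for $\mu$, extended by zero to the other graphs. Then
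\[
y\,(I-\mathcal A_\infty(w_0))=0 .
\]
We choose the edge $j_0$ so that $y_{j_0}\ne0$. Let $D$ be a closed disc centered at $w_0$, of arbitrarily small radius, on whose boundary $I-\mathcal A_\infty$ is invertible.

Suppose that, along a further subsequence, no $z(w)$ with $w\in D$ corresponds to an eigenvalue. By the Fredholm alternative, equation (\ref{eq}) with $\alpha=1$ has a unique solution, which is holomorphic in $w$ near $D$. The vector $\nu(w)$ is obtained from it by linear operations holomorphic in $z$, so it is holomorphic too. Proposition \ref{limit} applies to every sequence of points of $D$. Therefore, uniformly on $D$,
\[
(I-\mathcal A_\infty(w))\,\nu(w)=\nu^F+o(|\nu(w)|+1).
\]
It follows that $\nu$ is bounded on $\p D$, uniformly in $h$. By the maximum modulus principle, $\nu(w_0)$ is bounded. Multiplying the equation at $w_0$ by $y$, we find $y_{j_0}\nu_{j_0}^F=o(1)$, a contradiction.

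So for small $h$ there is an eigenvalue with $w\in D$. The radius of $D$ being arbitrary, part 2 is proved.

\subsection{The optimal wave number}

We write $\beta^2=\lambda s/\Lambda$. In the range of part 2 we have $s\Lambda\to\infty$, and (\ref{disp}) becomes
\[
\frac\Lambda\lambda\,\gamma_k=\ln(s\Lambda)-2\ln\ln(s\Lambda)+\ln\frac{\sigma^2}\lambda-s+o(1).
\]
The derivative of $x-2\ln x$ tends to $1$ at infinity. By the mean value theorem,
\begin{equation}\label{opt}
\frac\Lambda\lambda\,\gamma_k=\ln\Lambda-2\ln\ln\Lambda+\ln\frac{\sigma^2}\lambda+(1+o(1))\ln s-s+o(1).
\end{equation}
The admissible values of $\beta$ are spaced by $h$, so we can choose $k$ with $s\to1$. This gives the lower bound in (\ref{law}), and in particular $L\gamma(\epsilon)\to\infty$.

Now let $k$ be a maximizing wave number. By Corollary \ref{rough}, $\beta^2\le\re z\le C\ln L/L$, so that $\beta\ln L\to0$. By paragraph \ref{upper}, $\beta L\to\infty$. Thus (\ref{opt}) holds for this $k$. Comparison with the lower bound gives $(1+o(1))\ln s-s\ge-1+o(1)$, which forces $s\to1$. This proves part 3.

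\subsection{The limit measures}

For the eigenfunctions of part 4 we have $\re z=x_*+o(1/L)$, and Proposition \ref{limit} applies with $\alpha=0$. The component $B_3=i\omega/k$ is negligible by Lemma \ref{apriori}. By Lemma \ref{decay}, the limit measures are carried by the graphs.

Let $\Gamma$ be a graph which is not dominant. By (\ref{sub}), (\ref{gap}) and (\ref{finite}), the vector $\nu_\Gamma$ is negligible. Choose a fixed cutoff $\chi_0$, constant on streamlines, equal to $1$ near $\Gamma$ and to $0$ near the other graphs. By (\ref{control}), (\ref{localobs}) and Lemma \ref{decay}, $\|\chi_0\nabla\psi\cdot a\|$ is negligible. Lemma \ref{notcrit}, with $\eta$ an arbitrary negative power of $L$, shows that $\|\chi_0a\|$ is negligible. Hence $\Gamma$ carries no mass, and the theorem is proved. \QED

\section{Open questions}

\subsection{Degenerate graphs}

When II or III fails, we obtain only the upper bound of part 1. If the saddles of a graph have different exponents, the form of $\kappa_\Gamma$ suggests that $\lambda$ should be replaced by a harmonic mean of exponents along a cycle of edges. We have not proved this. We do not know the order of $\gamma(\epsilon)$ when $f'$ vanishes at all the saddle values.

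\subsection{Perturbation of the separatrices}

The scalar equations (\ref{om}) and (\ref{E}) rely on the invariance of the flow under vertical translations. They are lost when the third coefficient of an ABC flow is turned on and the separatrices split. The present method does not decide whether such a flow is a fast dynamo.

\end{document}
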